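\documentclass[leqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\sM}{\mathcal M}
\newcommand{\sD}{\mathcal D}
\newcommand{\GL}{{\rm GL}}
\newcommand{\DM}{{\rm DM}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Higher $K$-groups of reciprocity functors]
{Higher $K$-groups of reciprocity functors\\
and the Beilinson--Parshin conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
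We prove that the motivic cohomology $H^i(L,\Z(n))$ of any function field
$L$ in $d$ variables over a finite field vanishes in a sector
$i\ge(1-\epsilon_d)n+1$ with $\epsilon_d>0$. As a consequence, each higher
$K$-group of homotopy invariant reciprocity functors is torsion over $L$
once sufficiently many of the functors are $\G_m$.
\end{abstract}

\keywords{Reciprocity functor, motivic cohomology, higher Chow group,
homological stability}
\subjclass[2020]{19E15 (14F42, 19D45, 20G10)}
\maketitle

\section{Introduction}
Throughout, $k$ is a finite field of characteristic $p$, and $L$ is a
finitely generated extension of $k$ of transcendence degree $d$.
Ivorra and R\"ulling \cite{IvRu} attach a $K$-group $T(\sM_1,\dots,\sM_r)$
to any finite family of reciprocity functors. For homotopy invariant
Nisnevich sheaves with transfers it is given by Voevodsky's tensor product,
and for semi-abelian varieties it recovers Somekawa's $K$-group \cite{KY}.
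For such sheaves it is therefore the first of a sequence of groups
\[
T_j(\sM_1,\dots,\sM_r)(L):=H_j(\sM_1\otimes\dots\otimes\sM_r)(L)
\qquad(j\ge0),
\]
the product being formed in the triangulated category of effective motives.
The following examples show what these groups contain.
\begin{itemize}
\item[(i)]
With $n$ copies of $\G_m$ one obtains the motivic cohomology group
$H^{n-j}(L,\Z(n))$. For $j=0$ this is the Milnor $K$-group $K^M_n(L)$.
In general it is rationally the Adams eigenspace $K_{n+j}(L)^{(n)}$ of
Quillen's $K$-group.
\item[(ii)]
If one adds as a further factor the motive of a smooth projective
$k$-variety $X$ of dimension $r$, one obtains the higher Chow group
$CH^{r+n}(X_L,n+j)$.
\end{itemize}

R\"ulling and Yamazaki \cite{RY} study entries which make a $K$-group vanish
whatever the remaining entries are, in their case $\G_a$ together with an
abelian variety. For the multiplicative group, the corresponding statement
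is a long-standing conjecture. Beilinson and Parshin predict that
\begin{equation}\label{eq:BP}
H^i(L,\Q(n))=0\quad\text{unless } i=n\le d
\end{equation}
(see \cite{Ge}); the case $i=n$ goes back to Bass and Tate \cite{BT}.
This would imply that all the groups $T_j(\sM_1,\dots,\sM_r)(L)$ are torsion
when more than $d$ of the $\sM_i$ are $\G_m$.
We recall some of the earlier work on \eqref{eq:BP}.
\begin{itemize}
\item
It holds for $d=0$ by Quillen \cite{Qu} and for $d=1$ by Harder \cite{Ha}.
\item
Geisser \cite{Ge} deduces it from the Tate conjecture and the coincidence of
rational and numerical equivalence. Soul\'e \cite{So84} and Kahn \cite{Ka}
prove Parshin's conjecture for certain smooth projective varieties whose
motives come from curves.
\item
For arbitrary varieties, \'etale cohomology gives information on torsion and
divisibility; see \cite{CTS,GKR,HS} for recent results. It does not detect
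uniquely divisible subgroups, and these are what \eqref{eq:BP} has to exclude.
\end{itemize}

We prove \eqref{eq:BP}, for every $L$, on a set of bidegrees which has
positive density in the range $0\le i\le n$. Put
\[
c_d:=2\cdot3^d+2.
\]

\begin{thm}\label{thm:main}
Let $j\ge0$ and $n\ge(j+1)c_d$. Then
\begin{equation}\label{eq:main}
H^{n-j}(L,\Z(n))=0
\end{equation}
and
\begin{equation}\label{eq:stab}
H_{n+j}(\GL_n(L),\GL_{n-1}(L);\Q)=0.
\end{equation}
\end{thm}

In other words, $H^i(L,\Z(n))=0$ for $i\ge(1-1/c_d)n+1$.
Since the bound depends only on $d$, it can be applied to all points of a
variety at once. This yields a vanishing theorem in which the additional
entries are arbitrary.

\begin{cor}\label{cor:main}
Let $j\ge0$ and $n\ge c_{d+j}$.
\begin{enumerate}
\item
For every quasi-projective $L$-scheme $X$ of pure dimension $r$, possibly
singular, we have
\[
CH^{r+n}(X,n+j)=0.
\]
\item
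For all homotopy invariant Nisnevich sheaves with transfers
$\sM_1,\dots,\sM_r$ over $k$ we have
\[
T_j(\underbrace{\G_m,\dots,\G_m}_{n},\sM_1,\dots,\sM_r)(L)\otimes\Q=0.
\]
\end{enumerate}
\end{cor}

\begin{rmk}
\begin{enumerate}
\item
For a general field $F$, the Adams weights of $K_m(F)_\Q$ are at most $m$
\cite{So85}, and $H_m(\GL_n(F),\GL_{n-1}(F);\Q)$ vanishes for $m<n$
\cite{Su}. Theorem \ref{thm:main} improves the slope in both statements:
the weights of $K_m(L)_\Q$ are less than $\frac{c_d}{c_d+1}(m+1)$, and the
relative homology vanishes for $m\le(1+1/c_d)n-1$.
\item
By passing to the limit, Theorem \ref{thm:main} extends to every field of
transcendence degree $d$ over $\F_p$.
\item
We fall short of the full conjecture \eqref{eq:BP}. The sector narrows
exponentially as $d$ grows, and it does not reach the range $i\le0$ of the
Beilinson--Soul\'e conjecture. Part of the argument is valid in
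characteristic zero; see Theorem \ref{thm:general}.
\end{enumerate}
\end{rmk}

The results we quote are collected in \S\ref{sect:review}.
In \S\ref{sect:milnor} we treat the case $j=0$ with rational coefficients, by
placing a given symbol in a finitely generated group which is $2$-divisible
modulo torsion. In \S\ref{sect:gl} we pass from $j=0$ to all $j$. This step
is carried out on the homology of general linear groups, and rests on the
vanishing line for $E_\infty$-cells of Galatius, Kupers and
Randal-Williams \cite{GKRW}. The idea that this line converts the vanishing
of a Milnor $K$-group into a better stable range is theirs: they treat
fields with $K_2(F)_\Q=0$. We return to motivic cohomology in
\S\ref{sect:end}.

\section{Review of motivic cohomology and general linear groups}
\label{sect:review}

\subsection{Motives}\label{sect:motives}
Let $\DM$ be Voevodsky's category $\DM^{\rm eff}_-(k)$; see \cite{MVW}.
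The heart of its homotopy $t$-structure is the category of homotopy
invariant Nisnevich sheaves with transfers, and $\G_m=\Z(1)[1]$.
For $M\in\DM$ we put
\[
H_j(M)(L):=\varinjlim_U{\rm Hom}_{\DM}(M(U)[j],M),
\]
where $U$ runs through the dense open subsets of a smooth model of $L$.
We call $M$ \emph{connective} if its homology sheaves vanish in negative
degrees. A tensor product of connective objects is connective. Every
connective object is represented by a complex in non-negative homological
degrees whose terms are direct sums of sheaves $\Z_{\rm tr}(U)$ with $U$
smooth.

For any field $F$ we have $H^i(F,\Z(n))=CH^n(F,2n-i)$. This group is zero
for $i>n$ and equals $K^M_n(F)$ for $i=n$. If $X$ is smooth and projective
of pure dimension $r$ over $k$, duality gives
\begin{equation}\label{eq:duality}
H_j(M(X)\otimes\G_m^{\otimes n})(L)_\Q\cong CH^{r+n}(X_L,n+j)_\Q.
\end{equation}

\subsection{Finite coefficients}\label{sect:finite}
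Let $i<n$. For a prime $\ell\ne p$ we have
$H^i(L,\Z/\ell(n))\cong H^i_{\text{\'et}}(L,\mu_\ell^{\otimes n})$
by the theorem of Rost and Voevodsky \cite{Vo}, and $L$ has
$\ell$-cohomological dimension at most $d+1$. By Geisser and Levine
\cite{GL} we have $H^i(L,\Z/p(n))=0$. Hence
\begin{equation}\label{eq:finite}
H^i(L,\Z/\ell(n))=0\quad\text{for $d+1<i<n$ and every prime $\ell$.}
\end{equation}

\subsection{General linear groups}\label{sect:cells}
Let $F$ be an infinite field. Block sum of matrices turns
$\bigoplus_{n\ge0}C_*(B\GL_n(F);\Q)$ into an $E_\infty$-algebra, graded by
the \emph{rank} $n$ and equal to $\Q$ in rank zero. As the coefficients are
rational, it has a minimal model $(\Sym W,\partial)$. Here
\[
W=\bigoplus_{n\ge1,\;m\ge0}W_{n,m}
\]
is a vector space graded by the rank $n$ and the homological degree $m$, and
$\Sym W$ is the free graded commutative algebra on $W$, with signs governed
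by $m$. The derivation $\partial$ has bidegree $(0,-1)$ and satisfies
$\partial W\subset\Sym^{\ge2}W$. There is an isomorphism of algebras
\[
\bigoplus_{n,m}H_{n,m}(\Sym W)\cong\bigoplus_{n,m}H_m(\GL_n(F);\Q),
\]
and $W_{n,m}$ is the $E_\infty$-homology in bidegree $(n,m)$.
In particular $W_{1,m}=H_m(F^\times;\Q)$. We use the following two theorems.

\begin{thm}[Suslin \cite{Su}, see also \cite{NS}]\label{thm:suslin}
For $n\ge1$, the product map from $H_1(F^\times;\Z)^{\otimes n}$ to
$H_n(\GL_n(F);\Z)$ induces an isomorphism
\[
K^M_n(F)\cong H_n(\GL_n(F),\GL_{n-1}(F);\Z).
\]
\end{thm}

\begin{thm}[Galatius--Kupers--Randal-Williams \cite{GKRW}]\label{thm:gkrw}
We have $W_{n,m}=0$ for $m<2n-2$.
\end{thm}

The link with motivic cohomology is the following standard consequence of
the theory of Chern classes (compare \cite{So85}).

\begin{lem}\label{lem:chern}
Let $F$ be a field and $m,n\ge1$. If
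$H_m(\GL_{n-1}(F);\Q)\to H_m(\GL(F);\Q)$ is surjective, then
$H^{2n-m}(F,\Q(n))=0$.
\end{lem}
\begin{proof}
The universal Chern classes $c_n\in H^{2n}(B_\bullet\GL_r,\Z(n))$ are
compatible as $r$ varies, and they vanish for $r<n$. Pulling them back along
$B_\bullet\GL_r(F)\times\Spec F\to B_\bullet\GL_r$ as in \cite{Gi}, we obtain
a homomorphism
\[
c_n:H_m(\GL(F);\Q)\to H^{2n-m}(F,\Q(n))
\]
which kills the image of $H_m(\GL_{n-1}(F);\Q)$. Its composite with the
Hurewicz map is $(-1)^{n-1}(n-1)!$ times the $n$-th component of the Chern
character. The Chern character is an isomorphism
$K_m(F)_\Q\cong\bigoplus_nH^{2n-m}(F,\Q(n))$ \cite{Bl86,Bl94,Le}.
So $c_n$ is surjective, and under our assumption it is zero.
\end{proof}

\section{Case of Milnor $K$-groups}\label{sect:milnor}

\begin{prop}\label{prop:milnor}
If $n>2\cdot3^d$, then $K^M_n(L)\otimes\Q=0$.
\end{prop}
\begin{proof}
Take $f_1,\dots,f_n\in L^\times$. Let $B_m\subset L$ be the $\F_p$-vector
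space spanned by the monomials in the $f_i$ of degree at most $m$, and put
$h(m)=\dim B_m$. For large $m$, the function $h(m)$ is a polynomial of degree
$e=\dim\F_p[f_1,\dots,f_n]\le d$. Thus $h(3m)/h(m)$ tends to $3^e$, and we
can fix $m\ge1$ with
\begin{equation}\label{eq:count}
n\,h(m)>2\,h(3m).
\end{equation}
Let $G\subset K^M_n(L)\otimes\Q$ be the subgroup generated by the symbols
$\{a_1,\dots,a_n\}$ with $a_i\in B_m\setminus\{0\}$. It contains
$\{f_1,\dots,f_n\}$. Since $B_m$ is a finite set, $G$ is a free abelian group
of finite rank. It is therefore enough to show $G=2G$.

Let $a_1,\dots,a_n\in B_m\setminus\{0\}$, and consider the equation
\begin{equation}\label{eq:quadric}
a_1b_1^2+\dots+a_nb_n^2=0
\end{equation}
in unknowns $b_i\in B_m$. We count coefficients as in the proof of the
Tsen--Lang theorem. The left hand side lies in $B_{3m}$, so
\eqref{eq:quadric} is a system of $h(3m)$ homogeneous quadratic equations in
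$n\,h(m)$ variables over $\F_p$. By \eqref{eq:count} and the
Chevalley--Warning theorem it has a non-zero solution.

Let $I$ be the non-empty set of indices $i$ with $b_i\ne0$. Put $u_i=b_i$ for
$i\in I$ and $u_i=1$ for $i\notin I$, so that $u_i\in B_m\setminus\{0\}$ for
all $i$. A Milnor symbol whose entries add up to zero is trivial
\cite[Lemma 1.3]{Mi}. Applying this to the entries indexed by $I$, we get
\[
\{a_1u_1^2,\dots,a_nu_n^2\}=0.
\]
By multilinearity this says
\[
\{a_1,\dots,a_n\}
=-\sum_{\emptyset\ne J\subset\{1,\dots,n\}}2^{|J|}\,\{v^J_1,\dots,v^J_n\},
\]
where $v^J_i=u_i$ for $i\in J$ and $v^J_i=a_i$ otherwise. All symbols on the
right lie in $G$. Hence $\{a_1,\dots,a_n\}\in2G$.
\end{proof}

\section{Case of general linear groups}\label{sect:gl}

In this section the characteristic is arbitrary. We prove the following
theorem, of which the case $N=2$ is due to \cite{GKRW}.

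\begin{thm}\label{thm:general}
Let $F$ be an infinite field and $N\ge2$ an integer with
$K^M_N(F)\otimes\Q=0$. Then for all $j\ge0$ and $n\ge N+j(N+1)$ we have
\[
H_m(\GL_n(F),\GL_{n-1}(F);\Q)=0\quad\text{for } m\le n+j.
\]
\end{thm}

\subsection{Complexes over an exterior algebra}
Let $V$ be a $\Q$-vector space of any dimension, and let
$\Lambda=\bigwedge V$, graded with $V$ in degree one. For a graded vector
space $M$ we write $t(M)$ for the supremum of the degrees in which $M$ is
non-zero.

\begin{lem}\label{lem:exterior}
Let $N\ge2$, and let $\cdots\to A_2\to A_1\to A_0$ be a complex of graded free
right $\Lambda$-modules whose differentials preserve degrees. Assume that for
all $j\ge0$:
\begin{enumerate}
\item $A_j$ is generated in degrees at most $3j$;
\item $H_j(A)$ is annihilated by $\bigwedge^NV$.
\end{enumerate}
Then $t(H_j(A))\le N-1+j(N+1)$ for all $j\ge0$.
\end{lem}
\begin{proof}
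The Koszul resolution of the $\Lambda$-module $\Q$ has $a$-th term
$\Lambda\otimes S^aV$, where the symmetric power $S^aV$ sits in degree $a$.
So for any graded module $M$ we have
\begin{equation}\label{eq:tor}
t(\Tor^\Lambda_a(M,\Q))\le t(M)+a.
\end{equation}
Since the $A_j$ are free, there is a first quadrant spectral sequence of
graded vector spaces
\[
E^2_{a,b}=\Tor^\Lambda_a(H_b(A),\Q)\Longrightarrow
H_{a+b}(A\otimes_\Lambda\Q).
\]

We argue by induction on $j$. By (1) we have
$t(E^\infty_{0,j})\le3j\le j(N+1)$. No differential leaves the position
$(0,j)$. Those which arrive there start from subquotients of
$E^2_{r,j-r+1}$ with $2\le r\le j+1$. For these, \eqref{eq:tor} and the
inductive hypothesis give
\[
t(E^2_{r,j-r+1})\le N-1+(j-r+1)(N+1)+r=j(N+1)-(r-2)N.
\]
Consequently $E^2_{0,j}=H_j(A)\otimes_\Lambda\Q$ vanishes in degrees greater
than $j(N+1)$. In each such degree, every element of $H_j(A)$ lies in
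$H_j(A)\cdot V$. Using this $N$ times, we see that an element of degree at
least $N+j(N+1)$ lies in $H_j(A)\cdot\bigwedge^NV$. By (2) it is zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}
We use the notation of \S\ref{sect:cells}. Let $\sigma\in W_{1,0}=\Q$ be the
class of a point. It is a cycle, multiplication by it is injective on
$\Sym W$, and on homology this multiplication is the map induced by
$\GL_{n-1}(F)\to\GL_n(F)$. Hence the differential graded algebra
\[
A:=\Sym W/(\sigma)=\Sym(W/\Q\sigma)
\]
satisfies
\begin{equation}\label{eq:relative}
H_{n,m}(A)\cong H_m(\GL_n(F),\GL_{n-1}(F);\Q)\qquad(n\ge1),
\end{equation}
compatibly with the maps from $H_m(\GL_n(F);\Q)$.
Put $V=W_{1,1}=F^\times\otimes\Q$. It generates a subalgebra
$\Lambda=\bigwedge V$ of $A$, on which $\partial$ vanishes.

We first check that $W_{2,2}=0$. By Theorem \ref{thm:gkrw}, the algebra $A$
is zero in bidegree $(2,1)$. Thus its part $\bigwedge^2V\oplus W_{2,2}$ of
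bidegree $(2,2)$ consists of cycles. By minimality, the boundaries in this
bidegree lie in $\bigwedge^2V$. On the other hand $H_{2,2}(A)$ is spanned by
$\bigwedge^2V$, by Theorem \ref{thm:suslin}. This forces $W_{2,2}=0$.

Call $m-n$ the \emph{excess} of an element of bidegree $(n,m)$. Write
$W=\Q\sigma\oplus V\oplus W'$, where $W'$ is the sum of the remaining
$W_{n,m}$. A non-zero homogeneous element of $W'$ of rank $n$ has excess
$j\ge1$. For $n=1$ this holds by definition, and for $n\ge2$ it follows from
Theorem \ref{thm:gkrw} and $W_{2,2}=0$. Theorem \ref{thm:gkrw} also gives
$n\le j+2$, whence $n\le3j$. Rank and excess are additive, so the inequality
$n\le3j$ holds throughout $\Sym W'$.

Let $A_j$ be the part of $A=\Sym W'\otimes\Lambda$ of excess $j$, graded by
the rank. Then $A_j=0$ for $j<0$, and $A_0=\Lambda$. Each $A_j$ is a free
right $\Lambda$-module generated in ranks at most $3j$. The differential
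$\partial:A_j\to A_{j-1}$ preserves the rank and is right $\Lambda$-linear.
So condition (1) of Lemma \ref{lem:exterior} holds.

By \eqref{eq:relative}, Theorem \ref{thm:suslin} and our assumption, we have
$H_{N,N}(A)=0$. Every element of $\bigwedge^NV$ is therefore a boundary in
$A$. The product of a cycle and a boundary is a boundary, so condition (2)
holds as well.

Now let $n\ge N+j(N+1)$ and $m\le n+j$. If $m<n$, then $A$ is zero in
bidegree $(n,m)$. Otherwise Lemma \ref{lem:exterior} gives
$t(H_{m-n}(A))<n$. In both cases $H_{n,m}(A)=0$, and we conclude by
\eqref{eq:relative}.
\qed

\section{Proofs of the main results}\label{sect:end}

\subsection{Proof of Theorem \ref{thm:main}}
Let $n\ge(j+1)c_d$ and put $m=n+j$. We claim that
\begin{equation}\label{eq:allranks}
H_m(\GL_r(L),\GL_{r-1}(L);\Q)=0\quad\text{for all } r\ge n.
\end{equation}
If $L$ is finite, this holds because the groups $\GL_r(L)$ are finite.
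If $L$ is infinite, Proposition \ref{prop:milnor} allows us to apply
Theorem \ref{thm:general} with $N=c_d-1$. Since
$r\ge(j+1)c_d>N+j(N+1)$ and $m\le r+j$, the claim follows.
Its case $r=n$ is \eqref{eq:stab}.

By \eqref{eq:allranks}, the map $H_m(\GL_{n-1}(L);\Q)\to H_m(\GL(L);\Q)$ is
surjective. Lemma \ref{lem:chern} shows that $H^{n-j}(L,\Z(n))$ is a torsion
group. For any prime $\ell$, its $\ell$-torsion subgroup is a quotient of
$H^{n-j-1}(L,\Z/\ell(n))$. This group is zero by \eqref{eq:finite}, because
\[
n>n-j-1\ge(j+1)(c_d-1)\ge2\cdot3^d+1>d+1.
\]
We obtain \eqref{eq:main}.
\qed

\subsection{Proof of Corollary \ref{cor:main} (1)}
By Bloch's localization theorem \cite{Bl94}, the group $CH^{r+n}(X,n+j)$ has
a finite filtration whose graded pieces are subquotients of the groups
\[
\bigoplus_{x\in X_{(a)}}CH^{a+n}(L(x),n+j)
=\bigoplus_{x\in X_{(a)}}H^{(a+n)-(j-a)}(L(x),\Z(a+n))
\qquad(0\le a\le r).
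\]
Here $X_{(a)}$ is the set of points whose closure has dimension $a$.
For $a>j$ the cohomological degree exceeds the weight, so the summands are
zero. Let $a\le j$. The field $L(x)$ has transcendence degree $d+a$ over $k$.
Since $2c_e\le c_{e+1}$ for all $e\ge0$, we have
\[
(j-a+1)\,c_{d+a}\le2^{j-a}c_{d+a}\le c_{d+j}\le a+n.
\]
So these summands vanish by Theorem \ref{thm:main}.
\qed

\subsection{Proof of Corollary \ref{cor:main} (2)}
We work in $\DM$ with rational coefficients and fix $j$. Let $\sD$ be the
class of objects $M$ such that
\[
H_i(M\otimes\G_m^{\otimes n})(L)=0
\quad\text{for all } i\le j\text{ and all } n\ge c_{d+j}.
\]
It is stable under direct sums, direct summands, extensions, the shift $[1]$
and tensor product with $\G_m$. We have to show that it contains the
connective object $\sM_1\otimes\dots\otimes\sM_r$.
If $X$ is smooth and projective over $k$, then $M(X)\in\sD$ by
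\eqref{eq:duality} and part (1).

We show that $M(U)\in\sD$ for every connected smooth $k$-scheme $U$, by
induction on $\dim U$. Let $U'\subset U$ be a dense open subset. Stratify its
complement by smooth schemes $Z$, of codimensions $e\ge1$ in $U$. By the
Gysin triangles, the fibre of $M(U')\to M(U)$ is a successive extension of
the objects
\[
M(Z)(e)[2e-1]=M(Z)\otimes\G_m^{\otimes e}[e-1].
\]
These lie in $\sD$ by induction. Hence $M(U)\in\sD$ if and only if
$M(U')\in\sD$. By de Jong's theorem \cite{dJ}, we can choose $U'$ so that it
has a finite \'etale covering $U''$ which is a dense open subset of a smooth
projective variety. The equivalence just proved gives $M(U'')\in\sD$.
As $M(U')$ is a direct summand of $M(U'')$, we get $M(U)\in\sD$.

Finally let $M$ be connective, and represent it by a complex as in
\S\ref{sect:motives}. The subcomplex formed by the terms in degrees
$0,\dots,j$ is a successive extension of non-negative shifts of direct sums
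of motives $M(U)$, so it lies in $\sD$. The quotient complex has the form
$M'[j+1]$ with $M'$ connective. It lies in $\sD$ because
$M'\otimes\G_m^{\otimes n}$ is connective. Thus $M\in\sD$.
\qed

\end{document}
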